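# MODULES OVER THE RELATIVE SEMI-INFINITE WEIL COHOMOLOGY AND THE COULOMB BRANCH

Claude

*Autonomous unpublished manuscript*

*Abstract* - We study positive energy modules over the relative semi-infinite Weil cohomology of the loop algebra of a simple Lie algebra. This vertex algebra is the chiral algebra of $N=4$ super Yang-Mills theory. We prove that the self-extension algebra of its vacuum module is $\mathbb C[\mathfrak h\oplus\mathfrak h^*]^W$, as predicted by the Coulomb branch conjecture. We describe a principal series of modules by means of a Calogero-Moser operator with nilpotent coupling, and show that it contains all positive energy modules precisely in type $A$. In the other types we construct further modules, and obtain Lusztig's nonabelian Fourier matrices as modular transformations of supercharacters.

**MODULES SUR LA COHOMOLOGIE DE WEIL SEMI-INFINIE RELATIVE ET BRANCHE DE COULOMB**

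*Résumé* - Nous montrons que l'algèbre des auto-extensions du module du vide de la cohomologie de Weil semi-infinie relative est $\mathbb C[\mathfrak h\oplus\mathfrak h^*]^W$. Nous décrivons une série principale, qui contient tous les modules d'énergie positive précisément en type $A$. Dans les autres types nous construisons de nouveaux modules, et retrouvons les matrices de Fourier non abéliennes de Lusztig.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra with Cartan subalgebra $\mathfrak h$, Weyl group $W$ and loop algebra $\tilde{\mathfrak g}$. The semi-infinite Weil complex of B. Feigin and E. Frenkel [FF] gives the relative cohomology
$$V=H^{\frac\infty2+*}(\tilde{\mathfrak g},\tilde{\mathfrak g}_0,S^{\frac\infty2+*}(\tilde{\mathfrak g})).\tag{1.1}$$
E. Poletaeva found an action of the $N=4$ superconformal algebra $\hat S'(2,0)$ on $V$. She identified the degree zero part of $S'(2,0)$ with the superalgebra of operators of Kähler geometry, $L_0$ being the Laplacian, [P].

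The space $V$ is itself a vertex superalgebra. It reappeared in [B+] as the chiral algebra of four-dimensional $N=4$ super Yang-Mills theory. C. Beem and N. Garner developed its Hodge theory and proved that it is simple, [BG]. Y. He proved that for $\mathfrak{sl}(N)$ it is strongly generated by the Casimir multiplets, [He]. A free field description was proposed in [BMR], and related algebras were constructed on Hilbert schemes in [AKM].

Much less is known about the representations of $V$. For $\mathfrak{sl}(2)$, D. Adamović classified the simple modules in category $\mathcal O$, [Ad]. For $\mathfrak{sl}(N)$, irreducible characters were proposed in [LPY] on the basis of modular invariance, within the program of [SXY] relating modules to the Coulomb branch. K. Costello, T. Creutzig and D. Gaiotto conjectured that the ring of functions on the Coulomb branch of a three-dimensional gauge theory is the self-extension algebra of the vacuum of its boundary vertex algebra, in a suitable category of modules, [CCG]. For (1.1) the branch to be expected is $(\mathfrak h\oplus\mathfrak h^*)/W$.

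In this work we consider the modules of positive energy with respect to the Laplacian $L_0$, that is, the Ramond sector. We prove that in this category
$$\operatorname{Ext}^*(V,V)\cong\mathbb C[\mathfrak h\oplus\mathfrak h^*]^W\tag{1.2}$$
for every simple $\mathfrak g$ (Theorem 4.2). The vacuum belongs to a *principal series*. We show that this series is equivalent to the category of all modules over an explicit algebra $\bar Z$ of differential operators on $\mathfrak h$ with Grassmann coefficients (Theorems 3.2 and 4.1).

For $\mathfrak{sl}(N)$ we prove that $\bar Z$ is the whole Zhu algebra and that there are no other modules (Theorem 5.1). Thus the simple modules correspond to the simple $S_N$-equivariant $D$-modules on $\mathfrak h$, and those of lowest weight to the partitions of $N$.

In every other type we find modules outside the principal series (Corollary 6.1). We attach to each distinguished nilpotent orbit a family of modules whose supercharacters transform by Lusztig's Fourier matrix (Theorem 6.2). We do not classify the non-principal modules; a conjectural answer is given in Remark 6.2.

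Section 4 is related to two earlier results: the description of modules over chiral differential operators in [ACM], and the faithfulness theorem of [ADS], where two localizations exchanged by Fourier transform detect all modules. We use a larger family of localizations, and outside type $A$ it does not detect all modules.

## 2. The relative complex and its Zhu algebra

In this section and the next, $\mathfrak g$ may be any reductive Lie algebra of rank $r$ with a non-degenerate invariant symmetric form $(\cdot,\cdot)$. Let $G$ be a connected group with Lie algebra $\mathfrak g$.

Consider $\mathfrak g$-valued even fields $\gamma,\beta$ and odd fields $c,b$, of weights $0,1,0,1$. In an orthonormal basis
$$\beta^a(z)\gamma^{a'}(w)\sim\frac{\delta_{aa'}}{z-w},\qquad b^a(z)c^{a'}(w)\sim\frac{\delta_{aa'}}{z-w}.$$
Up to signs these are the operators $\beta,\gamma,\varepsilon,\tau$ of [P], in this order. Put $\psi^+=b$ and $\psi^-=\partial c$. The relative complex $C$ consists of the $G$-invariant Wick ordered polynomials in $\gamma,\beta,\psi^\pm$ and their derivatives. Its differential $d$ is the zero mode of the BRST current, and $V=H(C,d)$. The grading by weight is $V=\oplus_{n\ge0}V_n$, with $V_0=\mathbb C[\mathfrak g]^G=\mathbb C[\mathfrak h]^W$.

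The *order* of a monomial is the number of its factors $\partial^k\beta$ and $\partial^kb$. Each contraction lowers the order by one. Hence $\operatorname{gr}C$ is a Poisson vertex algebra. Its differential is the classical one: differentiate the formulae
$$d\gamma=-[c,\gamma],\quad d\beta=-[c,\beta],\quad dc=-\tfrac12[c,c],\quad db=\pm[\gamma,\beta]-[c,b],\tag{2.1}$$
and then set the undifferentiated $c$ equal to zero. We give $V$ the induced filtration.

According to [P, Theorem 5.2], the fields
$$E=\tfrac12(\gamma,\gamma),\quad F=\tfrac12(\beta,\beta),\quad\theta^\pm=(\gamma,\psi^\pm),\quad\eta^\pm=(\beta,\psi^\pm)$$
are cocycles. So is the conformal vector $L=\theta^+_{(0)}\eta^-=(\partial\gamma,\beta)-(\psi^+,\psi^-)$. Write $v_0$ for the weight preserving mode of $v$. Then
$$\eta_0^\pm=[F_0,\theta_0^\pm],\qquad L_0=[\theta_0^+,\eta_0^-].\tag{2.2}$$
Put $H_0=[F_0,E_0]$.

A $V$-module $M$ has *positive energy* if it is the sum of the generalized eigenspaces $M_h$ of $L_0$, and the real parts of the eigenvalues are bounded below. Let $\mathcal M$ be the category of such modules. As in [ADS], we disregard the parity of modules except in supercharacters. A *top* of $M$ is a nonzero $M_h$ such that $M_{h-n}=0$ for all integers $n>0$.

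Recall the Zhu algebra $Z(U)$ of a $\mathbb Z_{\ge0}$-graded vertex superalgebra $U$ (see [Z], [DK]). It acts on every top by zero modes. Conversely, every $Z(U)$-module is the degree zero part of a $\mathbb Z_{\geq0}$-graded $U$-module which it generates.

Suppose that $U$ has an order filtration as above, and put $R_U=\operatorname{gr}U/(\partial\operatorname{gr}U)$. Filter $Z(U)$ by order plus weight. The leading terms of Zhu's product, relations and commutator are $a_{(-1)}b$, $(\partial a)_{(-1)}b$ and $a_{(0)}b$. Thus there is a natural surjection of Poisson superalgebras
$$R_U\longrightarrow\operatorname{gr}Z(U).\tag{2.3}$$
We write $Z=Z(V)$.

Let $\Sigma$ be the root system, $\ell=|\Sigma^+|$, and $\Delta=\prod_{\alpha\in\Sigma}\alpha\in V_0$. Commuting a mode with $\Delta_0$ lowers its order, and commuting it with $F_0$ lowers the number of factors $\partial^k\gamma$. So $\operatorname{ad}\Delta_0$ and $\operatorname{ad}F_0$ are locally nilpotent on $Z$, and on the algebra generated by the modes in any module. Define automorphisms and elements of these algebras by
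$$g_t=\exp(t\operatorname{ad}F_0),\qquad\delta_t=g_t(\Delta_0),\qquad t=0,1,\dots,\ell.\tag{2.4}$$
Each $\operatorname{ad}\delta_t$ is locally nilpotent, so the powers of $\delta_t$ form an Ore set.

We call a vector *negligible* if for each $t$ it is killed by a power of $\delta_t$. A module is negligible if all its vectors are. The negligible vectors of $M\in\mathcal M$ form a submodule $M^{\rm neg}$, and $M/M^{\rm neg}$ has no nonzero negligible vectors.

## 3. Radial parts and a Calogero-Moser operator

Let $\mathfrak h^\circ=\{\Delta\ne0\}\subset\mathfrak h$. Fix an orthonormal basis $\epsilon_i$ of $\mathfrak h$, with coordinates $x_i$. Let $\mathcal F$ be the vertex superalgebra freely generated by $\mathbb C[\mathfrak h^\circ]$ and by fields $y_i,\psi_i^\pm$ of weight one, the only singular products being
$$y_i(z)f(w)\sim\frac{\partial f/\partial x_i}{z-w},\qquad\psi_i^+(z)\psi_j^-(w)\sim\frac{\delta_{ij}}{(z-w)^2}.\tag{3.1}$$
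The fields $y_i$ and $\psi_i^+$ have order one. That $V$ should be realized by $r$ copies of such free fields was proposed in [BMR].

Let $T$ be the maximal torus. The map $G/T\times\mathfrak h^\circ\to\mathfrak g$, $(gT,x)\mapsto\operatorname{Ad}_gx$, is a $W$-covering of the regular semisimple locus. Replacing polynomials in $\gamma$ by functions on this covering, as in [MSV], we obtain a complex $\tilde C\supset C$. On each weight space, $\Delta_0$ is the sum of multiplication by $\Delta$ and a commuting nilpotent operator. Hence $\tilde C^W=C[\Delta_0^{-1}]$.

**Theorem 3.1.-** *There is a $W$-equivariant filtered homomorphism $\iota$ from $\mathcal F$ to the cocycles of $\tilde C$, such that $\iota$ and $\operatorname{gr}\iota$ are quasi-isomorphisms.*

*Proof.-* The $x_i$ are invariant functions on the covering, hence cocycles. The gradient of $x_i$ is $v_i=\operatorname{Ad}_g\epsilon_i$. Its Hessian $A_i$ vanishes on $\operatorname{Ad}_g\mathfrak h$, and is the scalar $\alpha(\epsilon_i)/\alpha(x)$ on $\operatorname{Ad}_g\mathfrak g_\alpha$. Let $\phi_i,\phi_{ij}$ be the partial derivatives of $\log\Delta$ on $\mathfrak h^\circ$. Then
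$$(v_i,v_j)=\delta_{ij},\quad A_iv_j=0,\quad\operatorname{tr}A_i=\phi_i,\quad\operatorname{tr}A_iA_j=-\phi_{ij},\quad\operatorname{tr}(\partial A_i)A_j=-\tfrac12\partial\phi_{ij}.\tag{3.2}$$
In the last formula the variation of $g$ does not contribute, since $A_i$ and $A_j$ commute.

Consider the cocycles
$$\psi_i^\pm=\eta^\pm_{(0)}x_i=(v_i,\psi^\pm),\qquad q_i=F_{(0)}x_i=\;:\!(v_i,\beta)\!:.$$
By Wick's theorem and (3.2), they satisfy (3.1) with $q_i$ in place of $y_i$, and $q_i$ commutes with $\psi_j^\pm$. In the product of $q_i$ and $q_j$ only the double contraction survives:
$$q_i(z)q_j(w)\sim-\frac{\operatorname{tr}A_i(z)A_j(w)}{(z-w)^2}\sim\frac{\phi_{ij}(w)}{(z-w)^2}+\frac{\frac12\partial\phi_{ij}(w)}{z-w}.$$
The singular part of $q_i(z)\partial\phi_j(w)+\partial\phi_i(z)q_j(w)$ is twice this expression. So the fields $y_i=q_i-\frac12\partial\phi_i$ commute with each other. This defines $\iota$.

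Restricting invariants to the fibre over the base point of $G/T$ gives
$$\operatorname{gr}\tilde C=\mathbb C[\mathfrak h^\circ]\otimes\mathbb C[\partial^{k+1}\gamma,\partial^{k+1}c,\partial^k\beta,\partial^kb]_{k\ge0}^T.$$
Filter this by the number of displayed variables. The filtration is finite in each weight. By (2.1), the leading part of the differential is
$$\partial^{k+1}\gamma\mapsto[x,\partial^{k+1}c],\qquad\partial^kb\mapsto\pm[x,\partial^k\beta].$$
Since $\operatorname{ad}x$ is invertible on $\mathfrak h^\perp$, its cohomology is freely generated over $\mathbb C[\mathfrak h^\circ]$ by the $\mathfrak h$-components of the variables. These are the leading terms of $\partial^{k+1}x_i$, $\partial^ky_i$ and $\partial^k\psi_i^\pm$. Thus $\operatorname{gr}\iota$ is a quasi-isomorphism, and so is $\iota$. $\square$

We obtain a filtered homomorphism $\kappa:V\to H(\tilde C)^W=\mathcal F^W$. Localization is exact, so
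$$(\operatorname{gr}V)[\Delta^{-1}]=\operatorname{gr}\mathcal F^W.\tag{3.3}$$

*Remark 3.1.-* Restriction of all variables to $\mathfrak h$ kills the coboundaries of $\operatorname{gr}\tilde C$, and it is left inverse to $\operatorname{gr}\iota$. So the symbol of $\kappa(v)$ is the restriction to $\mathfrak h$ of the symbol of the cocycle $v$.

Let $D\subset D^\circ$ be the algebras of differential operators on $\mathfrak h$ and $\mathfrak h^\circ$, with $y_i=\partial/\partial x_i$ and $\nabla^2=\sum y_i^2$. Let $\Lambda$ be the exterior algebra on the $\psi_i^\pm$. Then $Z(\mathcal F)=D^\circ\otimes\Lambda$, and (2.3) is bijective for $\mathcal F$. Put $\pi=\prod_{\alpha>0}\alpha$, and define
$$\rho:Z\to(D^\circ\otimes\Lambda)^W,\qquad\rho(v)=\pi\,\kappa(v)\,\pi^{-1}.$$
Let $K$ be the kernel of $\rho$, and $\bar Z$ its image.

We use two known facts. First, $D\rtimes W$ is simple. So $D^W$ is Morita equivalent to it, and is Noetherian of finite global dimension. Second, $D^W$ is generated by $\mathbb C[x]^W$ and $\mathbb C[y]^W$, [LS]. Since $(\operatorname{ad}\frac12\nabla^2)^kf(x)=k!\,f(y)$ for $f$ homogeneous of degree $k$, it is generated by $\mathbb C[x]^W$ and $\nabla^2$.

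On $D$ we put $g_t=\exp(t\operatorname{ad}\frac12\nabla^2)$, so that $\delta_t=\Delta(x+ty)$.

**Lemma 3.1.-** *A negligible left or right $D^W$-module $X$ is zero.*

*Proof.-* We treat left modules. If $X\neq0$, then $D\otimes_{D^W}X$ is nonzero and negligible. Let $Y$ be a simple subquotient of it.

Each $\alpha(x+ty)$ is ad-locally nilpotent, so it is either injective or locally nilpotent on $Y$. Hence for each $t$ some $\alpha(x+ty)$ with $\alpha>0$ is locally nilpotent. There are $\ell+1$ values of $t$, so one root occurs twice. This gives locally nilpotent operators $a,a'$ whose commutator is a nonzero scalar. If $au=0$ and $u\ne0$, then $a^ka'^ku=k!\,[a,a']^ku\neq0$ for all $k$. This is a contradiction. $\square$

**Theorem 3.2.-**

*1) We have $\rho(f)=f$ for $f\in\mathbb C[\mathfrak h]^W$, and*
$$\rho(\theta^\pm)=\sum x_i\psi_i^\pm,\qquad\rho(F)=\frac12\nabla^2+\sum_{\alpha>0}\frac{\alpha(\psi^+)\alpha(\psi^-)}{\alpha(x)^2},\qquad\rho(L)=-\sum\psi_i^+\psi_i^-.\tag{3.4}$$

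*2) The algebra $\bar Z$ is generated by $\mathbb C[\mathfrak h]^W$, $\rho(\theta^\pm)$ and $\rho(F)$. For the decreasing filtration by degree in $\Lambda$, its associated graded algebra is $B=(D\otimes\Lambda)^W$.*

*3) A negligible left or right $\bar Z$-module is zero.*

*4) The left $Z$-module $K$ is negligible.*

*Proof.-* 1) The formula for $\theta^\pm$ follows from $\gamma=\sum x_iv_i$. Since $F$ has weight $2$ and ghost number $0$, we have $\kappa(F)=F'+\sum u_{ij}(x)\psi_i^+\psi_j^-$, where $F'$ is free of fermions.

On functions, $F_0$ is half the Laplacian of $\mathfrak g$. By (3.2), $F'_0$ therefore acts on $\mathbb C[\mathfrak h^\circ]$ as $\frac12(\nabla^2+\sum\phi_iy_i)$. This equals $\frac12\pi^{-1}\nabla^2\pi$, because $\pi$ is harmonic.

The Laplacian of $v_i$ is the gradient of $\phi_i$. So $F_0\psi_i^-=\frac12\sum_j\phi_{ij}\psi_j^-$ in $\tilde C$. In $\mathcal F$ the same product equals $-\sum_ju_{ij}\psi_j^-$. Hence $u_{ij}=-\frac12\phi_{ij}$, which gives $\rho(F)$. Now (2.2) gives $\rho(\eta^\pm)=\sum y_i\psi_i^\pm$, and then $\rho(L)$.

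2) Since $\operatorname{ad}F$ is locally nilpotent on $\bar Z$, so is $\operatorname{ad}\nabla^2$ on the associated graded algebra $\bar Z^{\rm gr}$.

An operator in $D^\circ$ killed by a power of $\operatorname{ad}\nabla^2$ lies in $D$. Indeed, its principal symbol $p$ has the property that $p(x+ty,y)$ is polynomial in $t$. So $p$ has no poles, and we can subtract an element of $D$ and use induction on the order. Thus $\bar Z^{\rm gr}\subset B$.

Let $B'\subset B$ be the associated graded algebra of the subalgebra generated by the listed elements. It contains $D^W$. It also contains $[\rho(\eta^\pm),f]=\sum(\partial f/\partial x_i)\psi_i^\pm$ for $f\in\mathbb C[\mathfrak h]^W$. The differentials of the basic invariants are independent at each point of $\mathfrak h^\circ$, so $B'[\Delta^{-1}]=B[\Delta^{-1}]$. Both algebras are stable under the $g_t$. Hence $B/B'$ is a negligible $D^W$-module, and $B'=B$ by Lemma 3.1.

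3) By 2), $\bar Z$ has a nilpotent ideal $\mathfrak n$ with $\bar Z/\mathfrak n=D^W$. Filter the module by the powers of $\mathfrak n$ and apply Lemma 3.1.

4) The algebra $\operatorname{gr}\mathcal F$ is the ring of functions on the arc space of $Y=\operatorname{Spec}R_{\mathcal F}$. Since $W$ acts freely on $Y$, the algebra $\operatorname{gr}\mathcal F^W$ is the ring of functions on the arc space of $Y/W$. By (3.3), $R_V[\Delta^{-1}]=R_{\mathcal F}^W$.

So the kernel of $R_V\to R_{\mathcal F}=\operatorname{gr}Z(\mathcal F)$ is $\Delta$-torsion. By (2.3), a power of $\Delta$ lowers the filtration degree of any given element of $K$. By induction, $K$ is $\Delta$-torsion. Finally, the ideal $K$ is stable under the $g_t$, so it is $\delta_t$-torsion for each $t$. $\square$

*Remark 3.2.-* The coupling constant of the Calogero-Moser operator $\rho(F)$ is nilpotent. In type $A$ it is the class of the diagonal in the cohomology of the square of an elliptic curve. Operators with couplings of this kind appear in [CG].

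## 4. The principal series and the Coulomb branch

Let $\mathcal P\subset\mathcal M$ be the full subcategory of modules with $M^{\rm neg}=0$. We call it the *principal series*.

**Theorem 4.1.-** *The functor $M\mapsto M_0$ is an equivalence between $\mathcal P$ and the category of all $\bar Z$-modules. The subcategory $\mathcal P$ is closed under subquotients, and the Yoneda groups $\operatorname{Ext}^k$ between its objects are the same in $\mathcal P$ and in $\mathcal M$.*

*Proof.-* **Step 1.** Let $M_h$ be a top of $M\in\mathcal P$. By Theorem 3.2, $KM_h\subset M^{\rm neg}=0$. Since $\rho(L)^{r+1}=0$, we get $h=0$. So $M=\oplus_{n\in\mathbb Z_{\ge0}}M_n$, the space $M_0$ is a $\bar Z$-module, and every nonzero submodule meets $M_0$. It follows that any $N\in\mathcal M$ with $N_0=0$ is negligible.

The operator equal to $(L_0-n)^{r+1}$ on $M_n$ is an endomorphism of $M$, and its image does not meet $M_0$. So it is zero.

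**Step 2.** Let $X$ be a $\bar Z$-module, and let $N$ be a graded module generated by its degree zero part $X$. Then $N\in\mathcal M$, and $N^{\rm neg}\cap X=0$ by Theorem 3.2, 3). Thus $N/N^{\rm neg}$ is an object of $\mathcal P$ with degree zero part $X$.

**Step 3.** We show that every $M\in\mathcal P$ is generated by $M_0$. By Step 2 we may add a direct summand and assume that $M_0$ is a faithful $\bar Z$-module.

Let $A_{nm}\subset\operatorname{Hom}(M_m,M_n)$ be the span of the products of modes, and let $1_n$ be the identity of $M_n$. Then $A_{00}=\bar Z$.

The elements of $A_{nm}$ killed on the left by a power of $\Delta_0$ form a subspace stable under $\operatorname{ad}F_0$, hence under the $g_t$. These elements therefore map $M_m$ into $M^{\rm neg}=0$. So left multiplication by each $\delta_t$ is injective on $A_{nm}$. Right multiplication is injective too, since the two commute and differ by a locally nilpotent operator. Thus the ring $\oplus A_{nm}$ embeds in its localization at each $\delta_t$.

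Fix $n>0$ and put $P=A_{n0}$, $P'=A_{0n}$. The $V$-module $\oplus_kA_{kn}/A_{k0}A_{0n}$ lies in $\mathcal M$ and vanishes in degree zero. By Step 1 it is negligible. So for each $\delta=\delta_t$ there is an identity
$$\delta^m1_n=\sum_jp_jp_j',\qquad p_j\in P,\quad p_j'\in P'.\tag{4.1}$$
After localization it reads $1_n=\sum p_j(p_j'\delta^{-m})$. Hence $P_\delta$ is a projective right $\bar Z_\delta$-module generated by the $p_j$. The quotient of $P$ by the submodule generated by the $p_j$, for all $t$, is negligible, and so it is zero. Thus $P$ is finitely generated.

By Theorem 3.2, $\bar Z$ is Noetherian. The group $\operatorname{Ext}^i_{\bar Z}(P,D^W)$ is a left $\bar Z$-module. Resolving $P$ by finitely generated free modules, we see that its localization at $\delta$ is
$$\operatorname{Ext}^i_{\bar Z_\delta}(P_\delta,D^W_\delta),$$
which vanishes for $i>0$. So $\operatorname{Ext}^i_{\bar Z}(P,D^W)$ is negligible, hence zero, for $i>0$.

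As $D^W$ has finite global dimension, the same vanishing holds with coefficients in any finitely generated right $D^W$-module. Filtering by the powers of $\mathfrak n$, we get it for any finitely generated right $\bar Z$-module. Therefore $P$ is projective.

Let $\varphi\in P^*=\operatorname{Hom}_{\bar Z}(P,\bar Z)$. By (4.1), $\varphi$ is left multiplication by $\sum\varphi(p_j)p_j'\delta^{-m}$. This element has the form $\delta^{-k}p'$ with $p'\in P'$. So the cokernel of $P'\to P^*$ is negligible, hence zero.

The dual basis lemma now gives $e\in PP'$ with $ep=p$ for all $p\in P$. By (4.1), $(1_n-e)\delta^m=0$, so $e=1_n$. Thus $M_n=PM_0$.

**Step 4.** Let $N\subset M\in\mathcal P$, and write $(M/N)^{\rm neg}=N'/N$. Then $(N'/N)_0$ is a negligible $\bar Z$-module, so $N'_0=N_0$. By Step 3, $N'=N$. So $\mathcal P$ is closed under quotients, as well as under submodules.

The functor $M\mapsto M_0$ is exact, faithful and essentially surjective. To see that it is full, take a homomorphism $M_0\to N_0$. Its graph generates a submodule of $M\oplus N$, which projects isomorphically onto $M$ by Steps 1 and 3.

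The functor $M\mapsto M^{\rm neg}$ on $\mathcal M$ is left exact. If $M\to N$ is surjective, the quotient of $N$ by the image of $M^{\rm neg}$ lies in $\mathcal P$. So this functor is exact. Hence the inclusion $\mathcal P\subset\mathcal M$ has the exact left adjoint $M\mapsto M/M^{\rm neg}$, and it preserves Yoneda groups. $\square$

We say that a simple module has *lowest weight* if $H_0$ is locally finite on its top, with the real parts of its eigenvalues bounded below.

**Corollary 4.1.-** *The simple objects of $\mathcal P$ correspond bijectively to the simple $D\rtimes W$-modules. Those of lowest weight are the modules $V_\sigma$, $\sigma\in\operatorname{Irr}W$, with tops $(\mathbb C[\mathfrak h]\otimes\sigma)^W$.*

*Proof.-* The nilpotent ideal $\mathfrak n$ kills every simple $\bar Z$-module, and $D^W$ is Morita equivalent to $D\rtimes W$. Modulo $\mathfrak n$ we have $H_0=\sum x_iy_i+r/2$. The lowest weight condition forces the $y_i$ to be locally nilpotent. A simple $D\rtimes W$-module with this property is $\mathbb C[\mathfrak h]\otimes\sigma$. $\square$

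**Theorem 4.2.-** *Let $\mathfrak g$ be simple. Then $V=V_{\rm sgn}$. In the category $\mathcal M$ there are isomorphisms, compatible with Yoneda products,*
$$\operatorname{Ext}^k(V_\sigma,V_{\sigma'})\cong\operatorname{Hom}_W(\sigma,S^k(\mathfrak h\oplus\mathfrak h)\otimes\sigma').\tag{4.2}$$
*In particular, $\operatorname{Ext}^*(V,V)\cong\mathbb C[\mathfrak h\oplus\mathfrak h^*]^W$ as graded algebras.*

*Proof.-* The ideal $V^{\rm neg}$ does not contain the vacuum, and $V$ is simple by [BG]. So $V\in\mathcal P$. Because of the conjugation in the definition of $\rho$, its top is the $\bar Z$-module $\pi\,\mathbb C[\mathfrak h]^W$. Hence $V=V_{\rm sgn}$.

By Theorem 4.1 we have to compute $\operatorname{Ext}_{\bar Z}(X,X')$, where $X,X'$ are the tops of $V_\sigma,V_{\sigma'}$. We use the bar complex $\operatorname{Hom}(\bar Z^{\otimes k}\otimes X,X')$. Let its $p$-th filtration step consist of the cochains which vanish on tensors of total degree greater than $p$ in $\Lambda$. This filtration is multiplicative, and finite for each $k$. The first term of its spectral sequence is $\operatorname{Ext}_B(X,X')$.

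The algebra $B$ is Morita equivalent to $(D\otimes\Lambda)\rtimes W$, since the symmetrizer generates the unit ideal of $D\rtimes W$. The Poincaré lemma gives $\operatorname{Ext}^*_D(\mathbb C[\mathfrak h],\mathbb C[\mathfrak h])=\mathbb C$. Koszul duality gives $\operatorname{Ext}^k_\Lambda(\mathbb C,\mathbb C)=S^k(\mathfrak h\oplus\mathfrak h)$, in internal degree $p=k$.

So the first term is the right side of (4.2), and it is concentrated on the line $p=k$. The higher differentials raise $k$ and lower $p$, hence vanish. For each $k$ there is only one graded piece, so the products agree as well. $\square$

## 5. The case of $\mathfrak{sl}(N)$

**Theorem 5.1.-** *Let $\mathfrak g=\mathfrak{sl}(N)$. Then $\rho$ is injective and $\mathcal P=\mathcal M$. Thus the category of positive energy $V$-modules is equivalent to the category of modules over the algebra generated by $\mathbb C[\mathfrak h]^W$ and the operators (3.4). Its simple lowest weight objects are indexed by the partitions of $N$.*

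*Proof.-* It suffices to show that $K=0$. Indeed, a top of $M^{\rm neg}$ would then be a nonzero negligible $\bar Z$-module, contrary to Theorem 3.2.

The algebras $V$, $Z$ and the map $\rho$ for $\mathfrak{gl}(N)$ are the tensor products of those for $\mathfrak{sl}(N)$ and $\mathfrak{gl}(1)$. So we may take $\mathfrak g=\mathfrak{gl}(N)$ with the trace form.

**Step 1.** We recall the algebra of formal traces (cf. [Ze], [He]). Let $\mathcal T$ be the span of the nonempty cyclic words in $\gamma,\beta,\psi^\pm$ and their derivatives, and put $C_\infty=S(\mathcal T)$.

Evaluation as Wick ordered products of traces maps $C_\infty$ to the complex $C$ of $\mathfrak{gl}(n)$. This map is injective on expressions with at most $n$ letters, [Pr]. Wick's theorem expresses the products and the differential of such expressions by formulae polynomial in $n$. The axioms of a differential vertex algebra hold for large $n$, hence for all $n$.

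We put $n=N$ in these formulae. Let $V_\infty=H(C_\infty)$, and let $V'\subset V$ be its image, with the image filtration.

In $\operatorname{gr}C_\infty$ only single contractions occur. So the differential preserves $\mathcal T$, and the bracket of two words is a sum of words, the empty word being read as $N$.

The letters $\partial^kc$, $\partial^k\gamma$, $\partial^k\beta$, $\partial^kb$ are dual to the basis $z^k$, $z^k\xi_1$, $z^k\xi_2$, $z^k\xi_1\xi_2$ of the augmentation ideal of $\mathbb C[z]\otimes\Lambda(\xi_1,\xi_2)$. By (2.1), $\mathcal T$ is the reduced cyclic cochain complex of this superalgebra. The reduced cyclic homology of a free supercommutative algebra is $\Omega/d\Omega$, where $\Omega$ is the positive weight part of its de Rham complex, [Lo].

Give $\gamma,\beta$ degree $1$, and give $\psi^\pm$ and $\partial$ degree $2$. Since $\Omega$ is acyclic, the Hilbert series of $H(\mathcal T)$ is
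$$\frac12\left(\frac{(1+t)^2(1+t^2)}{(1-t)^2(1-t^2)}-1\right)=\frac1{1-t^2}\left(\frac{(1+t^2)^2}{(1-t)^2}-1\right).\tag{5.1}$$

**Step 2.** Let $\mathfrak a=\mathbb C[x,y]\otimes\Lambda(\psi^+,\psi^-)$, with $\{y,x\}=1$ and $\psi^\pm$ Poisson central. Let $\mathfrak a_+$ be its augmentation ideal. Evaluation on $1\times1$ matrices maps $H(\mathcal T)$ to the arc algebra of $\mathfrak a$. Setting the derivatives to zero, we get a map to $\mathfrak a$. It respects brackets if the empty word is sent to $1$.

The words $\operatorname{tr}\gamma^k$, $\operatorname{tr}\beta^2$ and $\operatorname{tr}\beta\psi^\pm$ are cocycles of $C_\infty$. Their images $x^k$, $y^2$, $y\psi^\pm$ generate $\mathfrak a$ as a Lie superalgebra. Taking iterated $0$-th products, we find for each monomial $f\in\mathfrak a_+$ a cocycle of $C_\infty$ whose symbol $w_f$ lies in $\mathcal T$ and maps to $f$.

The classes $\partial^kw_f$ are linearly independent. Indeed, in the arc algebra the images of the $w_f$ are independent modulo derivatives, and $\partial$ is injective on the augmentation ideal. By (5.1), these classes form a basis of $H(\mathcal T)$.

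Thus all classes of $H(\operatorname{gr}C_\infty)=S(H(\mathcal T))$ lift to cocycles of $C_\infty$, and $\operatorname{gr}V_\infty=S(H(\mathcal T))$. Writing $\langle f\rangle$ for the class of $w_f$, we obtain
$$R_{V_\infty}=S(\mathfrak a_+),\qquad\{\langle f\rangle,\langle g\rangle\}=\langle\{f,g\}\rangle,\qquad\langle1\rangle=N.$$

**Step 3.** Let $I$ be the kernel of the Poisson surjection $S(\mathfrak a_+)\to\operatorname{gr}Z(V')$. For $f_0,\dots,f_N\in\mathfrak a$ put
$$\Phi(f_0,\dots,f_N)=\sum_{w\in S_{N+1}}\operatorname{sgn}(w)\prod_{\text{cycles }c\text{ of }w}\Big\langle\prod_{i\in c}f_i\Big\rangle,$$
with the usual signs for odd arguments. This expression is multilinear and supersymmetric. The element $\Phi(x,\dots,x)$ is $(N+1)!$ times the trace of $\gamma$ on $\Lambda^{N+1}\mathbb C^N$. It vanishes in $V_0$, so it lies in $I$.

Suppose that $k\le N$ and $\Phi(f_1,\dots,f_k,x,\dots,x)\in I$ for all $f_i$. Given $f_{k+1}$, choose $g\in\mathfrak a$ with $\{g,x\}=f_{k+1}$. The bracket with $\langle g\rangle$ preserves $I$, and acts on $\Phi$ through its arguments. It yields
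$$\pm(N+1-k)\,\Phi(f_1,\dots,f_{k+1},x,\dots,x)$$
plus terms already known to lie in $I$. By induction, all values of $\Phi$ lie in $I$.

Hence $\operatorname{gr}Z(V')$ is spanned by the monomials of length at most $N$ in the $\langle f\rangle$. By Remark 3.1, $\operatorname{gr}\rho$ sends $\langle f\rangle$ to $\sum_if(x_i,y_i,\psi_i^\pm)\in\mathfrak a^{\otimes N}$.

The images of these monomials are linearly independent. Indeed, for $k\le N$ the image of a nonzero monomial $\langle f_1\rangle\cdots\langle f_k\rangle$ contains $f_1\otimes\dots\otimes f_k\otimes1\otimes\dots\otimes1$. This term occurs in no other monomial of length at most $k$. Therefore $Z(V')\to D^\circ\otimes\Lambda$ is injective.

**Step 4.** We have $L\in V'$, and $L^{N+1}=0$ in $Z(V')$ by (3.4). Since $V_0\subset V'$, the operator $L_0$ would act on a top of the $V'$-module $V/V'$ by a positive integer. This is impossible. So $V=V'$ and $K=0$. $\square$

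*Remark 5.1.-* The equality $V=V'$ recovers the main step of He's theorem. The idea of excluding a lowest component of $V/V'$ is taken from [He], where it is carried out by a different method.

## 6. Twisted modules and the nonabelian Fourier transform

Let $\mathfrak g$ be simple and $G$ simply connected. Let $s\in G$ be a semisimple element whose centralizer $G^s$ is semisimple. Then $s$ has finite order and $G^s$ is connected. Let $\mathfrak g_\mu$ be the eigenspace of $s$ with eigenvalue $e^{2\pi i\mu}$. Choose an $\mathfrak{sl}(2)$-triple $(e,h,f)$ in $\mathfrak g_0$ whose centralizer $\Gamma$ in $G^s$ is finite.

For $a\in\Gamma$, decompose $\mathfrak g$ into irreducible $\mathfrak{sl}(2)$-modules on which $s$ and $a$ are scalars. Label a summand by $(j,\mu,\nu)$, where $j$ is its spin and the scalars are $e^{2\pi i\mu}$ and $e^{2\pi i\nu}$. Put $q=e^{2\pi i\tau}$ and $\zeta=e^{2\pi iu}$, and let $\vartheta$ be the odd Jacobi theta function. Define
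$$\Theta_{s,a}(\tau,u)=\prod_{(j,\mu,\nu)}\zeta^{-\mu}\,\frac{\vartheta(ju+\mu\tau+\nu)}{\vartheta((j+1)u+\mu\tau+\nu)}.\tag{6.1}$$
Each factor depends only on $\mu$ and $\nu$ modulo $\mathbb Z$.

**Theorem 6.1.-** *There is a module $M(s)\in\mathcal M$ with a commuting action of $\Gamma$, in which $s$ acts as $e^{2\pi iL_0}$ and*
$$\operatorname{str}\big(a\,q^{L_0}\zeta^{H_0}\big)=\Theta_{s,a}(\tau,u).\tag{6.2}$$
*The right side is expanded in $q$, and its coefficients in $\zeta^{-1}$.*

*Proof.-* Let $X$ be a $G^s$-equivariant module over the differential operators on $\mathfrak g_0$. Induce from it an $s$-twisted module over the fields $\gamma,\beta,c,b$. Its relative subcomplex is $(X\otimes\mathrm{Fock})^{G^s}$. Here $\mathrm{Fock}$ is freely generated, in each degree $n>0$, by one copy of $\mathfrak g_n$ for each of the four fields. The zero modes of the total currents need no correction, since $\mathfrak g_0$ has no nonzero characters.

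The elements of $C$ are fixed by $s$ and commute with the conditions defining the relative subcomplex. So its cohomology is an untwisted $V$-module.

The mode $\eta_0^-$ kills the states without oscillators, and $\theta_0^+$ preserves them. By (2.2), $L_0$ is therefore the oscillator degree. Likewise $H_0$ is the sum of the Euler operator on $X$, the constant $\frac12\dim\mathfrak g_0$, and the number of $\gamma$-oscillators minus the number of $\beta$-oscillators.

Let $U$ be the unipotent radical of the stabilizer of $e$ in $G^s$. Its Lie algebra is $\mathfrak g_0^e$. Take the direct image of $\mathcal O$, as a $D$-module, under the immersion
$$G^s/U\to\mathfrak g_0,\qquad gU\mapsto\operatorname{Ad}_ge.$$
Let $X$ be the sum of its cohomology modules, with alternating parities, and let $M(s)$ be the resulting $V$-module. The group $\Gamma$ acts by right translations. Right translation by $t^h$ covers the dilation by $t^2$ of $\mathfrak g_0$, and so determines the action of the Euler operator.

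The direct image is the cohomology of an equivariant sheaf on $G^s/U$. Its fibre has associated graded $S(\mathcal N)\otimes\det\mathcal N$, where $\mathcal N=\mathfrak g_0/[\mathfrak g_0,e]$. By Frobenius reciprocity, the required supertrace equals that on
$$\Lambda(\mathfrak g_0^e)^*\otimes S(\mathcal N)\otimes\det\mathcal N\otimes\mathrm{Fock}.\tag{6.3}$$
A summand of spin $j$ in $\mathfrak g_0$ has $j\geq1$. It contributes a vector of Euler degree $-j$ to $(\mathfrak g_0^e)^*$, and one of degree $-j-1$ to $\mathcal N$. On $\mathrm{Fock}$ the Euler degree is the eigenvalue of $h/2$. Thus the joint eigenspaces of $L_0$ and $H_0$ are finite-dimensional.

Twist the action of $\Gamma$ by the inverse of its character $\det\mathcal N$, which is trivial on $s$. Then $s$ acts as $e^{2\pi iL_0}$.

Put $\lambda=e^{2\pi i\nu}$. The labels are permuted by $(\mu,\nu)\mapsto(-\mu,-\nu)$, since $\mathfrak g$ is self-dual. The first three factors of (6.3), together with the constant in $H_0$, therefore give
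$$\prod_{(j,0,\nu)}\zeta^{-1/2}\,\frac{1-\lambda\zeta^{-j}}{1-\lambda\zeta^{-j-1}}.\tag{6.4}$$
In $\mathrm{Fock}$ the product over the weights of each summand telescopes, and gives
$$\prod_{(j,\mu,\nu)}\ \prod_{n\in\mu+\mathbb Z,\ n>0}\frac{(1-q^n\lambda\zeta^j)(1-q^n\lambda\zeta^{-j})}{(1-q^n\lambda\zeta^{j+1})(1-q^n\lambda\zeta^{-j-1})}.\tag{6.5}$$
By the product formula for $\vartheta$, the product of (6.4) and (6.5) is (6.1). The extra factors $\zeta^{1/2-\mu}$, $0<\mu<1$, cancel by self-duality. $\square$

**Corollary 6.1.-** *For a simple Lie algebra $\mathfrak g$, we have $\mathcal P=\mathcal M$ if and only if $\mathfrak g$ is of type $A$. In every other type there is a simple positive energy module on which $L_0$ has non-integral eigenvalues.*

*Proof.-* Type $A$ is Theorem 5.1. In every other type the highest root has a coefficient greater than one. The corresponding vertex of the fundamental alcove gives a non-central $s$ with $G^s$ semisimple. Take $e$ regular in $\mathfrak g_0$, and let $\mu\in(0,1)$ be minimal with $\mathfrak g_\mu\ne0$.

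The coefficient of $q^\mu$ in $\Theta_{s,1}$ is the product of (6.4) and
$$(\zeta-2+\zeta^{-1})\operatorname{tr}(\zeta^{h/2}\mid\mathfrak g_\mu).$$
It is nonzero. So $M(s)$ has a simple subquotient with $L_0$-eigenvalues in $\mu+\mathbb Z$. This module is not in $\mathcal P$, by Step 1 of Theorem 4.1. $\square$

Now let $e$ be a distinguished nilpotent element of $\mathfrak g$, and let $A$ be the finite centralizer of its triple in $G$. Theorem 6.1 applies to every $s\in A$, with $\Gamma=Z_A(s)$. For $\chi\in\operatorname{Irr}Z_A(s)$, let $\mathrm{ch}_{s,\chi}$ be the supercharacter of $\operatorname{Hom}_\Gamma(\chi,M(s))$.

Recall that Lusztig's Fourier matrix is indexed by the conjugacy classes of such pairs, [Lu]:
$$\{(s,\chi),(s',\chi')\}=\sum_g\frac{\chi(gs'g^{-1})\,\chi'(g^{-1}s^{-1}g)}{|Z_A(s)|\,|Z_A(s')|}.\tag{6.6}$$
The sum is over those $g\in A$ for which $gs'g^{-1}$ commutes with $s$.

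**Theorem 6.2.-** *We have*
$$\begin{aligned}\mathrm{ch}_{s,\chi}(\tau+1,u)&=\frac{\chi(s)}{\chi(1)}\,\mathrm{ch}_{s,\chi}(\tau,u),\\ \mathrm{ch}_{s,\chi}\Big(-\frac1\tau,\frac u\tau\Big)&=e^{-\pi i(\dim\mathfrak g)u^2/\tau}\sum_{(s',\chi')}\{(s,\bar\chi),(s',\chi')\}\,\mathrm{ch}_{s',\chi'}(\tau,u).\end{aligned}$$

*Proof.-* The first formula holds because $s$ acts as $e^{2\pi iL_0}$.

For the second, recall that $\vartheta(z/\tau;-1/\tau)$ equals $e^{\pi iz^2/\tau}\vartheta(z;\tau)$ up to a factor independent of $z$. So the factor of (6.1) labelled $(j,\mu,\nu)$ is transformed into $e^{-\pi i(2j+1)u^2/\tau}$ times the factor labelled $(j,\nu,-\mu)$. Hence
$$\Theta_{s,a}(-1/\tau,u/\tau)=e^{-\pi i(\dim\mathfrak g)u^2/\tau}\,\Theta_{a,s^{-1}}(\tau,u).$$
By (6.2),
$$\mathrm{ch}_{s,\chi}=\frac1{|Z_A(s)|}\sum_{a\in Z_A(s)}\overline{\chi(a)}\,\Theta_{s,a},\qquad\Theta_{a,s^{-1}}=\sum_{\chi'\in\operatorname{Irr}Z_A(a)}\chi'(s^{-1})\,\mathrm{ch}_{a,\chi'}.$$
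Substituting, and writing $a=gs'g^{-1}$, we obtain the coefficients (6.6). $\square$

*Remark 6.1.-* For the orbits $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$ we have $A=S_3,S_4,S_5$. So we obtain the exceptional Fourier matrices of sizes $8$, $21$ and $39$. We do not claim that the modules are simple, or that their supercharacters are linearly independent. The functions (6.1) are elliptic analogues of expressions for formal degrees, whose relation to the Fourier transform is studied in [CO].

For $G_2(a_1)$, the algebra $\mathfrak g$ is the sum of spin $1$ tensored with the permutation representation of $S_3$, and spin $2$ tensored with the sign. Expanding (6.1), one finds that four of the eight supercharacters begin with $\zeta-2+\zeta^{-1}$ times
$$q^{1/3},\qquad q^{1/2}(\zeta+\zeta^{-1}),\qquad q^{2/3}(\zeta^2+1+\zeta^{-2}),\qquad q.$$
The corresponding values of $e^{2\pi iL_0}$ are the Frobenius eigenvalues of the four cuspidal unipotent characters of $G_2$.

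*Remark 6.2.-* We conjecture that the simple lowest weight $V$-modules are in bijection with the unipotent characters of the split finite reductive group with Weyl group $W$. The two principal series should correspond, and $e^{2\pi iL_0}$ should give the root of unity attached to a character in [Lu]. Theorem 5.1 proves this in type $A$, and Corollary 4.1 accounts for the principal series in every type. The rest remains open.
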